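# Serrano's conjecture and the ampleness of strictly nef anticanonical divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Serrano's conjecture in every dimension, in its logarithmic form and with the optimal constant. If $(X,\Delta)$ is a complex projective semi-log canonical pair of dimension $n$ and $L$ is a strictly nef Cartier divisor, then $K_X+\Delta+tL$ is ample for all $t>n+1$. In particular, a projective manifold with strictly nef anticanonical divisor is Fano, as conjectured by Campana and Peternell.

## 1. Introduction

We work over $\mathbb C$, and boundaries have rational coefficients. A $\mathbb Q$-Cartier divisor is *strictly nef* if it has positive degree on every curve. Such a divisor need not be ample, as Mumford showed.

Campana and Peternell [CP] conjectured that a strictly nef anticanonical divisor on a projective manifold is ample. Serrano [Ser] conjectured more generally that $K_X+tL$ is ample for $t>\dim X+1$ whenever $L$ is a strictly nef line bundle. The version for log canonical (lc) pairs, with the bound $t>2\dim X$, is [Liu2, Conjecture 1.1]. We prove all these statements.

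**Theorem A.** *Let $(X,\Delta)$ be a projective semi-log canonical pair of dimension $n$, and let $L$ be a strictly nef Cartier divisor on $X$. Then $K_X+\Delta+tL$ is ample for every $t>n+1$.*

The constant is optimal, as $\mathbb P^n$ shows.

**Corollary 1.1.** *Let $(X,\Delta)$ be a projective semi-log canonical pair of dimension $n$.*

1. *If $-(K_X+\Delta)$ is nef, every strictly nef $\mathbb Q$-Cartier $\mathbb Q$-divisor on $X$ is ample. In particular, if $-(K_X+\Delta)$ is strictly nef, it is ample.*
2. *If $X$ is smooth and $\mathcal E$ is a vector bundle of rank $r$ with $\mathcal O_{\mathbb P(\mathcal E)}(1)$ strictly nef, then $K_X+s\det\mathcal E$ is ample for $s>1+n/r$. In particular, $X$ is Fano if $\bigwedge^kT_X$ is strictly nef for some $1\le k\le n$.*

Part (1) contains the other two conjectures studied in [Liu2]: the ampleness conjecture and the log version of the Campana–Peternell conjecture.

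Theorem A follows from a birational statement, conjectured by Campana, Chen and Peternell [CCP, §2] in terms of "almost strictly nef" divisors.

**Theorem B.** *Let $T$ be a smooth projective variety of dimension $n\geq 1$. Let $f\colon T\to W$ be a morphism to a projective variety, generically finite onto its image, and let $L$ be a strictly nef Cartier divisor on $W$. Then $K_T+tf^*L$ is big for every $t>n+1$.*

### Previous results

Serrano's conjecture was proved for surfaces, and for smooth threefolds other than Calabi–Yau threefolds with $L\cdot c_2=0$, in [Ser, CCP]. It was proved for Kodaira dimension at least $n-2$ in [CCP], and for $K$-trivial fourfolds with vanishing irregularity in [LM].

The Campana–Peternell conjecture was proved for surfaces by Maeda [Mae] and for threefolds by Serrano. Singular threefolds are treated in [Ueh, LOWYZ, Liu2]. In arbitrary dimension, Li, Ou and Yang [LOY] proved that $X$ is rationally connected if some $\bigwedge^kT_X$ is strictly nef. Liu [Liu1, Liu2] showed that in a smooth four-dimensional counterexample, $-K_X$ has numerical dimension two and is linearly equivalent to a prime Calabi–Yau divisor.

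The strongest previous result I know is in the 2026 preprint [OA2] of OpenAI, which builds on the log abundance preprint [OA1]. Its generalised abundance theorem implies Serrano's conjecture for klt pairs with $K_X+\Delta$ *pseudo-effective*. Combined with Liu's work, it also gives the Campana–Peternell conjecture for smooth fourfolds.

### What is new

The main new case is that of uniruled varieties of arbitrary dimension. This is the case in which the Campana–Peternell conjecture lies. Generalised abundance is false there: on the blow-up of $\mathbb P^2$ at nine very general points, $-K$ is nef and positive on every curve but one, yet it is not numerically semiample.

The framework of Sections 5 and 6 is due to [OA1, §§7–9] and [OA2]. It produces many jets on a $\mathbb P^1$-bundle over $X\times X$ by excluding moving subvarieties and correspondences, and then contradicts this with a Frobenius determinant. The use of Birkar–Zhang's theorem in Lemma 3.3 also follows [OA2]. In those papers the framework is applied to non-uniruled varieties. Three ingredients remove that restriction here.

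- Induction on Theorem B reduces the problem to a canonical variety on which $L+K_X$ and $L-K_X$ are both nef.
- If $L$ is then not big, all prime divisors have uniformly large degree for the polarisations we use (Lemmas 3.2 and 4.1(a)). This develops an adjunction argument from [Ser, CCP, LM, Liu2]. It excludes multisections and ramified correspondences without any abundance theorem.
- Strict nefness and bend-and-break bound the slopes of $\Omega_X$, although generic semipositivity is unavailable (Lemma 4.1(c)).

The parts of the framework that we need are proved below. No result of [OA1] or [OA2] is assumed.

## 2. Preliminaries

Varieties are irreducible and reduced. "Very general" means outside a countable union of proper closed subsets. We often denote a divisor and its pullback by the same letter. We use the standard material in [KM, Laz], including the monotonicity of intersection numbers of nef divisors.

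### 2.1. Quoted results

**(R1) Extremal contractions** ([F1], [F2, Theorem 1.1]). The cone and contraction theorems hold for projective lc pairs. Let $\varphi$ contract a $(K_X+\Delta)$-negative extremal ray. If $L$ is Cartier and $K_X+\Delta+rL$ is numerically trivial over the base of $\varphi$, with $r>0$, then the positive-dimensional fibres of $\varphi$ have dimension at least $r-1$.

**(R2) Relative models** ([BCHM]). A projective birational morphism from a smooth variety has a relative canonical model. If $X$ is klt and $D$ is a prime divisor on $X$, there is a small projective birational morphism $X'\to X$ for which the strict transform of $D$ is $\mathbb Q$-Cartier and relatively ample.

**(R3) Subadjunction** ([FH, Theorem 1.2]). Let $Z$ be normal and projective, with $\Delta\ge0$ and $K_Z+\Delta$ $\mathbb Q$-Cartier. Let $V$ be an lc centre; the pair need only be lc at the generic point of $V$. On some resolution $\widetilde V\to V$,
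$$(K_Z+\Delta)|_{\widetilde V}\sim_{\mathbb Q}K_{\widetilde V}+B+M,$$
where $M$ is nef and the pushforward of $B$ to the normalisation of $V$ is effective.

**(R4) Effective birationality** ([BZ, Theorem 1.3]). For each $n$ there is an integer $m_n>0$ with the following property. If $T$ is smooth projective of dimension at most $n$, $M$ is nef and Cartier, and $K_T+M$ is big, then $|m_n(K_T+M)|$ defines a birational map.

**(R5) Bend-and-break for foliations** (Miyaoka and Shepherd-Barron; see [Spi, Theorem 2.27]). Let $X$ be normal and projective of dimension $n$, let $P$ be ample, and let $\mathcal F\subset T_X$ be a foliation. Let $C$ be a general complete intersection curve of members of $|mP|$, with $m\gg0$. If $\deg\mathcal F|_C>0$, then $X$ contains a rational curve $\Gamma$ with
$$P\cdot\Gamma\le 2n\,\frac{P\cdot C}{\deg\mathcal F|_C}.$$

**(R6) Duality** ([BDPP, Theorem 2.2]). If a divisor $D$ on a smooth projective $n$-fold is not pseudo-effective, then $D\cdot H_1\cdots H_{n-1}<0$ for some very ample divisors $H_i$ on a higher smooth projective birational model.

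**(R7) Basepoint-free theorem of Reid–Fukuda type** ([F3]). Let $(X,\Delta)$ be a projective lc pair and $D$ a nef Cartier divisor. If $D-(K_X+\Delta)$ is nef, big, and big on every positive-dimensional lc centre, then $D$ is semiample.

**Lemma 2.1.** *Let $(X,\Delta)$ be a projective lc pair of dimension $n$. Let $L$ be a nef Cartier divisor that is positive on every $(K_X+\Delta)$-negative curve. Then $K_X+\Delta+(n+1)L$ is nef.*

*Proof.* Otherwise this divisor is negative on a $(K_X+\Delta)$-negative extremal ray. The ray is spanned by a curve, so $L$ is positive on it. Hence $K_X+\Delta+rL$ vanishes on it for some $r>n+1$, contradicting (R1). ∎

### 2.2. Upper bounds for canonical classes

Let $V$ be a projective variety of dimension $d>0$ and $G$ a $\mathbb Q$-Cartier divisor on $V$. We write
$$K_V\preccurlyeq G$$
if there are a resolution $\rho\colon\widetilde V\to V$ and an effective $\mathbb Q$-divisor $E$ on $\widetilde V$, whose image has codimension at least two in $V$, such that $\rho^*G+E-K_{\widetilde V}$ is pseudo-effective. The relation persists when a nef divisor is added to $G$.

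**Lemma 2.2.**

(a) *Let $(Z,\Delta)$ be as in (R3), and let $V$ be $Z$ or a positive-dimensional lc centre. Then $K_V\preccurlyeq(K_Z+\Delta)|_V$.*

*In (b)–(d), assume that $K_V\preccurlyeq G$.*

(b) *$\operatorname{vol}(K_{\widetilde V}+\rho^*G')\le\operatorname{vol}(G+G')$ for every $\mathbb Q$-Cartier divisor $G'$ on $V$.*

(c) *If $T$ is the normalisation of $V$ and $Q$ is ample on $V$, then $K_T\cdot Q^{d-1}\le G\cdot Q^{d-1}$.*

(d) *If $V'$ is a positive-dimensional component of a very general fibre of a surjective morphism $V\to W$, then $K_{V'}\preccurlyeq G|_{V'}$.*

*Proof.* Part (a) is clear for $V=Z$, and otherwise follows from (R3) with $E$ the negative part of $B$. For (b), adding a pseudo-effective divisor does not decrease volume, and adding $E$ to a pullback does not change it. For (c), intersect with $\rho^*Q^{d-1}$.

In (d), $V'$ is resolved by a component of a very general fibre of $\widetilde V\to W$. The canonical class of this component is the restriction of $K_{\widetilde V}$. The restriction of $E$ has image of codimension at least two in $V'$, by a dimension count. Finally, a pseudo-effective class is a limit of a sequence of effective classes, so it stays pseudo-effective on each component of a very general fibre. ∎

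### 2.3. Moving centres

Let $Q$ be an ample $\mathbb Q$-divisor on a projective variety $Z$ of dimension $N$, and let $z$ be a smooth point. Let $\varepsilon(Q;z)$ be the Seshadri constant, and put
$$w(Q;z)=\sup\{\operatorname{mult}_zD:\ 0\le D\sim_{\mathbb Q}Q\}.$$
The following inequalities are standard [Laz, 1.1.31 and 5.1.9]:
$$\varepsilon(Q;z)\le (Q^N)^{1/N}\le w(Q;z),\qquad Q^{\dim V}\cdot V\ge\varepsilon(Q;z)^{\dim V}\ \text{ for subvarieties } V\ni z.\tag{2.1}$$

The next lemma uses the differentiation method of Ein, Küchle and Lazarsfeld [EKL]; compare [OA1, §7].

**Lemma 2.3.** *Assume that $Z$ is normal, $K_Z$ is $\mathbb Q$-Cartier, and $z$ is very general. Let $s,\delta>0$ be rational numbers with $\varepsilon(Q;z)<s$ and $w(Q;z)>s+N\delta$. Then there is a subvariety $V\ni z$ of dimension $d$, with $0<d<N$, such that*
$$Q^d\cdot V\le\delta^{d-N}Q^N,\qquad K_V\preccurlyeq\Big(K_Z+\frac N\delta Q\Big)\Big|_V.$$

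*Proof.* Let $kQ$ be Cartier. Let $H_j(z)\subset H^0(Z,kQ)$ be the space of sections of order at least $j$ at $z$, and let $B_j(z)$ be its common zero set.

*Claim.* Let $z$ be general, and let $V\subset B_j(z)$ be a subvariety containing $z$. Then every section in $H_{j+e}(z)$ has order at least $e$ along $V$.

Choose a smooth affine open set $U\subset Z$, with étale coordinates, over which the spaces $H_j(z)$ form vector bundles $\mathcal H_j$. We may assume that only finitely many of these are nonzero. Sections of $\mathcal H_j$ are the sections of $\mathrm{pr}_2^*(kQ)$ on $U\times Z$ of order at least $j$ along the diagonal. Let $\mathcal B_j$ be their common zero set. Shrink $U$ so that each component of each $\mathcal B_j$ that meets the diagonal contains it.

For $z\in U$, the set $\{z\}\times V$ lies in a component $\mathcal V$ of $\mathcal B_j$. This component contains $(z,z)$, hence the diagonal, so it dominates $Z$. Extend a given element of $H_{j+e}(z)$ to a section $\sigma$ of $\mathcal H_{j+e}$. Its derivatives of order at most $e$ in the coordinates of $U$ are sections of $\mathcal H_j$, so they vanish on $\mathcal V$. By generic smoothness of $\mathcal V\to Z$, the $U$-directions span the normal space of $\mathcal V$ at a general point. Thus $\sigma$ has order at least $e$ there. By semicontinuity, the same holds at every point of $\mathcal V\cap(U\times Z_{\rm reg})$. Restricting to $\{z\}\times Z$ proves the claim.

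As $z$ is very general, the claim holds for all $k$. Choose $k$ so that $ks$ and $e=k\delta$ are integers and $H_{ks+Ne}(z)\neq0$. Since $\varepsilon(Q;z)<s$, the set $B_{ks}(z)$ contains a curve $\Gamma$ through $z$. Choose a chain
$$\Gamma\subset V_0\subset\dots\subset V_N\subsetneq Z,$$
where $V_i$ is a component of $B_{ks+ie}(z)$. For dimension reasons, $V_i=V_{i+1}=:V$ for some $i$. Put $d=\dim V$ and $c=N-d$.

Let $\mathfrak b$ be the base ideal of the linear system $\Lambda=|H_{ks+(i+1)e}(z)|$. In the regular local ring $(\mathcal O_{Z,V},\mathfrak m)$, it is $\mathfrak m$-primary. By the claim, it is contained in $\mathfrak m^e$.

Intersect $c$ general members of $\Lambda$ successively, at each step discarding the components that do not contain $V$. These intersections are proper, because $V$ is a component of the base locus. At the end, $V$ occurs with multiplicity at least $e^c$. As $Q$ is ample, $e^c\,Q^d\cdot V\le k^cQ^N$. This is the first inequality.

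Let $\tau\le c/e$ be the log canonical threshold of $\mathfrak b$ at the generic point of $V$. Take an integer $h>\tau$ and general members $D_1,\dots,D_h\in\Lambda$. Then $V$ is an lc centre of $(Z,\frac\tau h\sum D_i)$. The boundary is $\mathbb Q$-linearly equivalent to $\tau kQ$, and $\tau k\le N/\delta$. Apply Lemma 2.2(a). ∎

## 3. The inductive setting

We prove Theorem B by induction on $n$. It is clear for curves. **Until the end of Section 6, we fix $n\ge2$ and assume Theorem B in all dimensions less than $n$.**

**Proposition 3.1.** *Let $X$ be a projective variety of dimension $n$ with canonical singularities. Let $L$ be a strictly nef Cartier divisor such that $L+K_X$ and $L-K_X$ are nef. Then $L$ is big.*

*Proof that Proposition 3.1 implies Theorem B in dimension $n$.* Finite pullback preserves strict nefness. By Stein factorisation, we may therefore assume that $W$ is normal and $f$ is birational. Let $g\colon X\to W$ be the relative canonical model, so that $X$ is canonical and $K_X$ is $g$-ample. Put $L_0=g^*L$. Since $X$ is canonical, $K_T+tf^*L$ and $K_X+tL_0$ have the same volume.

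No $K_X$-negative curve is contracted by $g$. So $G_0=K_X+(n+1)L_0$ is nef by Lemma 2.1. Put
$$G=G_0+(n+2)L_0.$$
This divisor is strictly nef, because $G_0$ is positive on the curves contracted by $g$ and $L_0$ is positive on all others. Moreover,
$$G-K_X=(2n+3)L_0,\qquad G+K_X=2G_0+L_0$$
are nef. Proposition 3.1, applied to a Cartier multiple of $G$, shows that $G$ is big. For every $s>0$, the divisor $G_0+sL_0$ is a positive multiple of $G$ plus a nef divisor, so it is big. ∎

We prove Proposition 3.1 by contradiction. **From now until the end of Section 6, $X$ and $L$ satisfy its hypotheses and $L^n=0$.**

Fix an ample Cartier divisor $A$. Let $\nu$ be the largest integer with $L^\nu\cdot A^{n-\nu}>0$, so that $1\le\nu\le n-1$. Put
$$\alpha=L^\nu\cdot A^{n-1-\nu}.$$
Then $\alpha\cdot A>0$ and $\alpha\cdot L=0$. Since $L\pm K_X$ are nef, we also have $\alpha\cdot K_X=0$.

**Lemma 3.2.** *Every prime divisor $D\subset X$ satisfies $\alpha\cdot D\ge1$.*

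*Proof.* By (R2), take a small morphism $h\colon X'\to X$ such that the strict transform $D'$ is $\mathbb Q$-Cartier and $h$-ample. Then $K_{X'}=h^*K_X$, and $(X',\epsilon D')$ is klt for a small rational $\epsilon>0$.

No $(K_{X'}+\epsilon D')$-negative curve is contracted by $h$. So $K_{X'}+\epsilon D'+(n+1)L$ is nef by Lemma 2.1. Adding the nef divisor $L-K_{X'}$, we see that $G=D'+tL$ is nef for $t\gg0$.

By Lemma 2.2(a), $K_{D'}\preccurlyeq(K_{X'}+D')|_{D'}$. Theorem B in dimension $n-1$ and Lemma 2.2(b) show that $(K_{X'}+D'+(n+1)L)|_{D'}$ is big. Adding $L-K_{X'}$ again, we find that $G|_{D'}$ is big for $t\gg0$. Hence
$$G^n\ge G^{n-1}\cdot D'>0.$$
So $G$ is big, and $G-cA$ is pseudo-effective for some $c>0$. Therefore
$$\alpha\cdot D=\alpha\cdot G\ge c\,\alpha\cdot A>0.$$
The left side is an integer. ∎

**Lemma 3.3.** *Let $V$ be a projective variety of dimension $d$, with $0<d<n$, and let $f\colon V\to X$ be generically finite onto its image. Let $\lambda>n+1$ be an integer and $Q$ an ample $\mathbb Q$-divisor on $V$ with $Q-\lambda f^*L$ nef. If $K_V\preccurlyeq\beta Q$ for a rational $\beta>0$, then*
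$$\lambda-n-1\le m_n^{\,n}(\beta+1)^n\,Q^d.$$

*Proof.* By induction, $K_{\widetilde V}+(n+1)L$ is big. By (R4), on a higher smooth model $m_n(K_{\widetilde V}+(n+1)L)$ is linearly equivalent to a big basepoint-free divisor $H$ plus an effective divisor. A general complete intersection curve of members of $|H|$ is not contracted in $X$. So $H^{d-1}\cdot L\ge1$. By Lemma 2.2(b),
$$(\beta+1)^dQ^d\ \ge\ \operatorname{vol}(K_{\widetilde V}+\lambda L)\ \ge\ \Big(\frac H{m_n}+(\lambda-n-1)L\Big)^d\ \ge\ \frac{\lambda-n-1}{m_n^{\,d-1}}.\qquad∎$$

A *quasi-étale cover* is a finite surjective morphism of normal varieties that is étale in codimension one. Let $\Sigma\subset X\times X$ be the union of the images of all morphisms $(f_1,f_2)\colon T\to X\times X$ for which $f_1$ and $f_2$ are both quasi-étale covers.

**Lemma 3.4.** *A very general point of $X\times X$ does not lie in $\Sigma$.*

*Proof.* Quasi-étale covers of $X$ are étale over $X_{\rm reg}$, whose fundamental group is finitely generated. So there are only countably many of them. The automorphism group scheme of a projective variety has countably many components. It follows that $\Sigma$ is covered by the images of countably many morphisms
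$$\operatorname{Aut}^0(T)\times T\to X\times X,\qquad(g,u)\mapsto(f_1(u),f_2(gu)),$$
with $f_1,f_2\colon T\to X$ quasi-étale. We show that none of these is dominant.

If one is dominant, then $\operatorname{Aut}^0(T)$ has a dense orbit. The wedge of $n$ generically independent vector fields gives an effective Weil divisor $D\sim-K_T$. Since $K_T=f_1^*K_X$ and $\alpha\cdot K_X=0$, we have $\alpha\cdot f_{1*}D=0$. Lemma 3.2 gives $D=0$, so $K_T\sim0$.

The variety $T$ is canonical [KM, 5.20], hence not uniruled. So $\operatorname{Aut}^0(T)$ has no nontrivial connected linear subgroup, and it is an abelian variety by Chevalley's theorem. Its dense orbit is closed, so $T$ is an abelian variety. A line bundle on an abelian variety with zero top self-intersection is numerically trivial on a positive-dimensional abelian subvariety. This contradicts the strict nefness of $f_1^*L$. ∎

## 4. Polarisations of small volume

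Put $\eta=1/20$. For an integer $\lambda\ge2$, the function $a\mapsto(\lambda L+aA)^n$ increases continuously from $0$ to $\infty$. We can therefore choose rational numbers $a=a(\lambda)>0$ such that the ample divisors
$$P=P_\lambda=\lambda L+aA$$
satisfy $P^n\to\eta^n$ as $\lambda\to\infty$. The divisors $P-\lambda L$ and $P\pm\lambda K_X$ are nef. Every curve on $X$ has $P$-degree at least $\lambda$.

**Lemma 4.1.**

(a) *$\inf_D P^{n-1}\cdot D\to\infty$ as $\lambda\to\infty$, where $D$ runs over all prime divisors of $X$.*

(b) *For $\lambda\gg0$ and very general $x\in X$, we have $\varepsilon(P;x)\ge\eta/2$ and $w(P;x)\le2\eta$.*

(c) *For $\lambda>4n^3$ there are an integer $m$, with $mP$ very ample, and a smooth connected curve $C\subset X_{\rm reg}$ cut out by $n-1$ members of $|mP|$, with the following properties. The number $b=P\cdot C/(2n)$ is an integer, and $T_X|_C\otimes\mathcal B$ is ample for a line bundle $\mathcal B$ of degree $b$ on $C$.*

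*Proof.* (a) Since $P^n\ge\lambda^\nu a^{n-\nu}$, we have $a\to0$. For $a\le\lambda$, the definition of $\nu$ gives $P^n\le\lambda^\nu a^{n-\nu}(L+A)^n$. By Lemma 3.2,
$$P^{n-1}\cdot D\ \ge\ \lambda^\nu a^{n-1-\nu}\ \ge\ \frac{P^n}{a\,(L+A)^n}\ \longrightarrow\ \infty.$$

(b) For large $\lambda$ we have $3\eta/4<(P^n)^{1/n}<7\eta/4$. Suppose that one of the two assertions fails. By (2.1), Lemma 2.3 applies to $(X,P)$ with $\delta=\eta/(4n)$ and with $s=\eta/2$ or $s=7\eta/4$, respectively. We obtain $V\subset X$ of dimension $d$, with $0<d<n$, such that
$$P^d\cdot V\le\delta^{d-n}P^n,\qquad K_V\preccurlyeq(1+n/\delta)P|_V.$$
Lemma 3.3 then bounds $\lambda$ in terms of $n$.

(c) Take $m$ large and divisible, so that $b=m^{n-1}P^n/(2n)$ is an integer, and take $C$ general. Let $\mathcal F\subset T_X$ be the maximal destabilising subsheaf with respect to $P$. By the Mehta–Ramanathan–Flenner theorem [Fle], $\mathcal F|_C$ is the maximal destabilising subbundle of $T_X|_C$. Let $\mu$ be its slope.

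Suppose $\mu>0$. Then $\mathcal F$ is a foliation. Indeed, $\bigwedge^2\mathcal F|_C$ is zero or semistable of slope $2\mu$, so it has no nonzero map to $(T_X/\mathcal F)|_C$, and the bracket map vanishes. The curve supplied by (R5) has $P$-degree at least $\lambda$. Hence
$$\mu\le\frac{2n}{\lambda}\,P\cdot C.$$
This inequality also holds if $\mu\le0$.

Let $\mathcal G\subset\Omega_X|_C$ be a nonzero subbundle. Its annihilator in $T_X|_C$ has rank at most $n-1$ and degree $\deg\mathcal G-K_X\cdot C$. Since $K_X\cdot C\le P\cdot C/\lambda$,
$$\deg\mathcal G\le\frac{1+2n(n-1)}{\lambda}\,P\cdot C<b.$$
So every nonzero quotient bundle of $T_X|_C\otimes\mathcal B$ has positive degree. This bundle is ample by Hartshorne's criterion [Har]. ∎

## 5. A large Seshadri constant

Subscripts $1$ and $2$ on divisors of $X$ denote pullback from the two factors of $X\times X$. Let
$$\pi\colon Z=\mathbb P\big(\mathcal O(L_1)\oplus\mathcal O(L_2)\big)\to X\times X,\qquad N=\dim Z=2n+1.$$
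Let $\xi$ be the tautological divisor, with $\pi_*\mathcal O(\xi)=\mathcal O(L_1)\oplus\mathcal O(L_2)$. It is nef and $\pi$-ample. There are two disjoint sections $S_i\sim\xi-L_i$, and
$$K_Z\sim (K_X)_1+(K_X)_2+L_1+L_2-2\xi.$$
Let $f_1,f_2\colon Z\to X$ be the projections.

Put $\delta=2N\cdot16^n$. Fix a positive integer $q$, independent of $\lambda$, such that
$$v:=Nq\binom{2n}{n}\eta^{2n}>(N+1+N\delta)^N.$$
Consider the ample divisor
$$Q=P_1+P_2+q\xi.$$
The divisors $Q-P_i$, $Q-S_i$, $Q-K_Z$ and $Q+(K_X)_i$ are nef.

**Proposition 5.1.** *For $\lambda\gg0$ and very general $z\in Z$, we have $\varepsilon(Q;z)\ge N+1$.*

*Proof.* We have
$$Q^N=\sum_{k=1}^N\binom Nk q^k\,(P_1+P_2)^{N-k}\cdot\sum_{i+j=k-1}L_1^iL_2^j.$$
The term with $k=1$ tends to $v$. The others are $O(1/\lambda)$, because $P-\lambda L$ is nef. So for large $\lambda$,
$$(N+1+N\delta)^N<Q^N<2v.$$
By Lemma 4.1(a), we may also assume that
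$$P^{n-1}\cdot D>3q\quad\text{for every prime divisor }D\subset X.\tag{5.1}$$

Write $\pi(z)=(x,y)$. Since $z$ is very general, we have $z\notin S_1\cup S_2$ and $(x,y)\notin\Sigma$, and Lemma 4.1(b) holds at $x$ and $y$.

Suppose that $\varepsilon(Q;z)<N+1$. Lemma 2.3 gives a subvariety $V\ni z$ of dimension $d$, with $0<d<N$, such that
$$Q^d\cdot V<\frac{2v}{\delta}<q\Big(\frac\eta2\Big)^{2n},\qquad K_V\preccurlyeq2Q|_V.\tag{5.2}$$

*Step 1: $\pi|_V$ is generically finite onto its image.* Otherwise $V=\pi^{-1}(U)$, where $U\ni(x,y)$ has dimension $d-1$. Projecting a curve through $(x,y)$ to a factor on which it is nonconstant shows that $\varepsilon(P_1+P_2;(x,y))\ge\eta/2$. By (2.1),
$$Q^d\cdot V\ge q\,(P_1+P_2)^{d-1}\cdot U\ge q(\eta/2)^{d-1}.$$
This contradicts (5.2).

*Step 2: passage to an $n$-dimensional subvariety.* After interchanging the factors if necessary, we are in one of two cases.

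- **(I)** The map $f_2|_V$ has positive-dimensional general fibres over its image. Let $V'$ be a component of a very general one.
- **(II)** Both $f_1|_V$ and $f_2|_V$ are generically finite onto their images. Let $V'=V$.

In both cases $\dim V'>0$ and $V'\not\subset S_1\cup S_2$. The map $f_1|_{V'}$ is generically finite onto its image; in case (I) this follows from Step 1. We claim that
$$Q^{\dim V'}\cdot V'\le q,\qquad K_{V'}\preccurlyeq2Q|_{V'}.\tag{5.3}$$
In case (II) this is contained in (5.2). In case (I), the second assertion is Lemma 2.2(d). For the first, let $e$ be the dimension of $W=f_2(V)$. Since $y\in W$,
$$Q^d\cdot V\ \ge\ Q^{d-e}\cdot P_2^e\cdot V\ \ge\ (Q^{d-e}\cdot V')(P^e\cdot W)\ \ge\ (\eta/2)^n\,Q^{d-e}\cdot V'.$$
Together with (5.2), this proves the claim.

If $\dim V'<n$, then (5.3) and Lemma 3.3 give $\lambda\le n+1+(3m_n)^nq$. So for large $\lambda$ we have $\dim V'=n$.

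*Step 3: the intersection with the two sections.* Let $T$ be the normalisation of $V'$, and write $f_i\colon T\to X$ for the induced maps. As $Q-P_i$ is nef, (5.1) gives:

$(*)$ A prime divisor $D'\subset T$ that is mapped onto a divisor of $X$ by $f_1$ or $f_2$ satisfies $Q^{n-1}\cdot D'>3q$.

The effective Cartier divisors $S_i|_T$ satisfy $Q^{n-1}\cdot S_i|_T\le Q^n\cdot V'\le q$. Put
$$E=(S_2-S_1)|_T\sim f_1^*L-f_2^*L.$$
By $(*)$, no component of $E$ is mapped onto a divisor by $f_1$ or $f_2$.

In case (I), $f_2$ is constant on $T$. Then
$$0=E\cdot(f_1^*A)^{n-1}=\deg(f_1)\,L\cdot A^{n-1}>0,$$
which is absurd.

So we are in case (II). The divisor $-E$ is $f_1$-nef, and $E$ is $f_2$-nef. Apply the negativity lemma [KM, 3.39] to the birational parts of the Stein factorisations of $f_1$ and $f_2$. It gives $E\ge0$ and $E\le0$, so $E=0$.

Since $S_1$ and $S_2$ are disjoint, $V$ meets neither of them. Thus $V$ contains no fibre of $\pi$, and $T\to X\times X$ is finite. Also $f_1^*L\sim f_2^*L$. By strict nefness, a curve contracted by one of the $f_i$ is contracted by the other. Therefore $f_1$ and $f_2$ are both finite.

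*Step 4: ramification.* Write $K_T=f_i^*K_X+R_i$, where $R_i$ is the effective integral ramification divisor. By (5.3) and Lemma 2.2(c),
$$Q^{n-1}\cdot R_i\ \le\ Q^{n-1}\cdot(2Q-(K_X)_i)\cdot V\ \le\ 3q.$$
Since $f_i$ is finite, $(*)$ forces $R_i=0$. So $f_1$ and $f_2$ are quasi-étale covers. As $z\in V$, this gives $(x,y)\in\Sigma$, a contradiction. ∎

## 6. Reduction modulo $p$

We now finish the proof of Proposition 3.1. The argument is a version of the Frobenius comparison of [OA1], with all slope estimates made on one fixed curve.

### 6.1. The data

Fix $\lambda\ge2q$ so large that Lemma 4.1(b), Lemma 4.1(c) and Proposition 5.1 hold, and that $P^n\le(2\eta)^n=10^{-n}$. Fix $m$, $C$, $b$ and $\mathcal B$ as in Lemma 4.1(c). Fix a very general point $z\in Z$, lying over $(x,y)$.

Let $Y\to X$ be a projective resolution that is an isomorphism over $X_{\rm reg}$. Write $K_Y=K_X+B$, with $B$ effective and exceptional. We regard $C$, $x$ and $y$ as lying on $Y$, and we replace $Z$ by its pullback to $Y\times Y$.

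By Proposition 5.1 and the description of Seshadri constants by jets [Laz, 5.1.17], there is a multiple $k$ of $m$ such that
$$kQ\text{ separates }(Nk+1)\text{-jets at }z.\tag{6.1}$$

Let $E_y$ be the exceptional divisor of the blow-up of $Y$ at $y$. The divisor $2P+B-\frac12E_y$ is not pseudo-effective. Otherwise $3P+B-\frac12E_y$ would be big, and pushing an effective representative forward to $X$ would give $w(P;y)\ge1/6>2\eta$.

By (R6), there is a product $\gamma$ of $n-1$ very ample divisors on a smooth projective birational model $Y'\to\operatorname{Bl}_yY$ such that $(2P+B)\cdot\gamma<\frac12E_y\cdot\gamma$. The divisors $L-K_X$ and $P-(q+\frac12)L$ are nef, and $B\geq 0$. Hence
$$(\theta_1P+\theta_2K_Y+\theta_3L)\cdot\gamma<\tfrac12E_y\cdot\gamma\qquad\text{for }0\le\theta_1\le1,\quad 0\le\theta_2\le\tfrac12,\quad 0\le\theta_3\le q.\tag{6.2}$$

Spread out over a finitely generated $\mathbb Z$-subalgebra of $\mathbb C$ the smooth varieties, morphisms, points and line bundles above. Include the equations of $C$ in $Y$ and finitely many sections that realise (6.1). Smoothness, ampleness and the surjectivity of the jet map are open conditions, and intersection numbers are constant.

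For arbitrarily large primes $p$, we thus obtain the same data over an algebraically closed field $\Bbbk$ of characteristic $p$. We keep the same notation. Statements (6.1) and (6.2) remain true, $C$ is a smooth connected complete intersection, and $T_Y|_C\otimes\mathcal B$ is ample. Only $p$ varies from now on.

Let $F$ denote absolute Frobenius. Put
$$r=k\lfloor p/k\rfloor,\qquad M=\mathcal O_Y(rP),\qquad M'=\mathcal O_Y(rP+rqL),$$
and
$$\mathcal E=F_*(M\boxtimes M')=F_*M\boxtimes F_*M'.$$
This is a vector bundle of rank $R=p^{2n}$ on $Y\times Y$. We write $L^j$ for $\mathcal O_Y(jL)$. By the projection formula,
$$H_j:=H^0\big((M\otimes L^{pj})\boxtimes(M'\otimes L^{-pj})\big)=\operatorname{Hom}\big(L^{-j}\boxtimes L^{j},\,\mathcal E\big).$$
This identification twists scalars by Frobenius. As $\Bbbk$ is perfect, this affects neither spans nor dimensions.

### 6.2. Full rank at $(x,y)$

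**Lemma 6.1.** *For $p\gg0$, the spaces $H_0,\dots,H_q$ together span the fibre of $\mathcal E$ at $(x,y)$.*

*Proof.* Multiplying sections in (6.1) shows that $rQ$ separates jets of order $\lfloor p/k\rfloor(Nk+1)$ at $z$. This order is at least $Np$ for large $p$. The ideal $\mathfrak m_z^{[p]}$ generated by the $p$-th powers of elements of $\mathfrak m_z$ contains $\mathfrak m_z^{Np}$. So, after local trivialisation, $H^0(Z,rQ)$ surjects onto
$$\mathcal O_{Z,z}/\mathfrak m_z^{[p]}=\Lambda[t]/(t^p-t_0^p),\qquad\Lambda=\mathcal O_{Y\times Y,(x,y)}/\mathfrak m_{(x,y)}^{[p]}.$$
Here $t$ is the fibre coordinate given by the ratio of local generators of $L_1$ and $L_2$, and $t_0=t(z)$. The space $\Lambda$ is the fibre of $\mathcal E$ at $(x,y)$.

A section of $rQ$ has the form
$$\sum_{i=0}^{rq}\sigma_it^i,\qquad \sigma_i\in H^0\big((M\otimes L^i)\boxtimes(M'\otimes L^{-i})\big).$$
In the $\Lambda$-basis $1,t,\dots,t^{p-1}$, its coefficient of $1$ is $\sum_jt_0^{pj}\sigma_{pj}$. Here $\sigma_{pj}\in H_j$ and $0\le j\le rq/p\le q$. By surjectivity, these coefficients fill $\Lambda$. ∎

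### 6.3. Few sections on the diagonal

**Lemma 6.2.** *For $p\gg0$, we have $h^0(Y,F_*M\otimes F_*M')<R/2$. Moreover,*
$$c_1(F_*M)\equiv p^{n-1}\Big(rP+\frac{p-1}2K_Y\Big).\tag{6.3}$$

*Proof.* We use the canonical filtration of $F^*F_*M$ [Sun, Theorem 3.7]. Let $I$ be the ideal of the diagonal in $Y\times Y$. Then
$$F^*F_*M=\mathrm{pr}_{1*}\big(\mathrm{pr}_2^*M\otimes\mathcal O/I^{[p]}\big).$$
The powers of $I$ give a filtration with graded pieces $M\otimes\Theta^\ell$, for $0\le\ell\le n(p-1)$. Here $\Theta^\ell$ is the degree-$\ell$ part of $\operatorname{Sym}^\bullet\Omega_Y$ modulo the ideal generated by $p$-th powers of one-forms. A local basis consists of the monomials of degree $\ell$ with all exponents less than $p$. Symmetrisation embeds $\Theta^\ell$ as a subbundle of $\Omega_Y^{\otimes\ell}$.

The ranks of the $\Theta^\ell$ add up to $p^n$. Their first Chern classes add up to $p^n\frac{p-1}2K_Y$, since each exponent has mean $(p-1)/2$. As $F^*$ multiplies first Chern classes by $p$, this proves (6.3).

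Put $\mathcal G_\ell=M\otimes M'\otimes\Theta^\ell$. The projection formula gives
$$h^0(F_*M\otimes F_*M')=h^0(F^*F_*M\otimes M')\le\sum_\ell h^0(Y,\mathcal G_\ell).$$

Positive tensor powers of the ample bundle $T_Y|_C\otimes\mathcal B$ are ample [Bar]. So every line subsheaf of $\Omega_Y^{\otimes\ell}|_C$ has degree at most $\ell b$, and $\ell b\le\frac p2P\cdot C$. Since $\lambda\ge2q$, we also have $\deg(M\otimes M')|_C\le\frac{5p}2P\cdot C$. Thus every line subsheaf of $\mathcal G_\ell|_C$ has degree at most $3p\,P\cdot C$.

Consequently, for $j\ge0$, no nonzero section of $\mathcal G_\ell(-jmP)|_C$ vanishes at $3p\,P\cdot C+1$ given points. So
$$h^0\big(C,\mathcal G_\ell(-jmP)|_C\big)\le(3p\,P\cdot C+1)\operatorname{rk}\mathcal G_\ell,$$
and the left side is zero when $j>3p/m$.

Filter $H^0(Y,\mathcal G_\ell)$ by the order of vanishing along $C$. The conormal bundle of $C$ is $\mathcal O_C(-mP)^{\oplus(n-1)}$. There are at most $(3p/m+1)^{n-1}$ monomials of degree at most $3p/m$ in $n-1$ variables. Summing over $\ell$ and using $P\cdot C=m^{n-1}P^n$, we get
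$$h^0(F_*M\otimes F_*M')\le p^n\Big(\frac{3p}m+1\Big)^{n-1}\big(3p\,m^{n-1}P^n+1\big)=\big(3^nP^n+o(1)\big)\,p^{2n}.$$
Finally, $3^nP^n\le(3/10)^n<1/2$. ∎

### 6.4. The contradiction

By Lemma 6.1, there are integers $j_1,\dots,j_R\in[0,q]$ and a homomorphism
$$\Phi\colon\bigoplus_{i=1}^RL^{-j_i}\boxtimes L^{j_i}\longrightarrow\mathcal E$$
that is an isomorphism at $(x,y)$.

On the diagonal, the source of $\Phi$ is trivial and the target is $F_*M\otimes F_*M'$. The image of $\Phi$ at $(y,y)$ is therefore spanned by values of global sections of $F_*M\otimes F_*M'$. By Lemma 6.2, $\Phi$ has rank less than $R/2$ at $(y,y)$.

Now restrict $\det\Phi$ to $Y\times\{y\}$. It is nonzero at $x$, so it defines an effective divisor $D$ on $Y$. A determinant vanishes to order at least the corank of its matrix, so $\operatorname{mult}_yD>R/2$. By (6.3),
$$\frac1RD\ \equiv\ \frac1R\Big(p^nc_1(F_*M)+\sum_ij_iL\Big)\ \equiv\ \frac rp\,P+\frac{p-1}{2p}\,K_Y+\frac{\sum_i j_i}{R}\,L.$$
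Thus (6.2) gives $(D-\frac R2E_y)\cdot\gamma<0$. But $D-\frac R2E_y$ is effective on $Y'$, and $\gamma$ is a product of ample divisors. This is a contradiction.

This proves Proposition 3.1, and hence Theorem B in every dimension. ∎

## 7. Proofs of Theorem A and Corollary 1.1

*Proof of Theorem A.* Ampleness can be checked on the components of the normalisation. With the conductor added to the boundary, these are lc pairs, and $L$ remains strictly nef on them. So we may assume that $(X,\Delta)$ is lc. Since $L$ is nef, it suffices to treat rational $t>n+1$.

Put $G=K_X+\Delta+tL$. By Lemma 2.1, $G$ is a nef divisor plus $(t-n-1)L$, so it is strictly nef. Let $V$ be $X$ or a positive-dimensional lc centre. By Lemma 2.2(a), Lemma 2.2(b) and Theorem B,
$$\operatorname{vol}(G|_V)\ge\operatorname{vol}(K_{\widetilde V}+tL)>0.$$

Choose $k\ge2$ with $kG$ Cartier. Then
$$kG-(K_X+\Delta)=(k-1)G+tL$$
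is nef, and it is big on every such $V$. By (R7), $G$ is semiample. Being strictly nef, it defines a finite morphism, so it is ample. ∎

*Proof of Corollary 1.1.* (1) We may assume that the strictly nef divisor $L$ is Cartier. Then
$$(n+2)L=\big(K_X+\Delta+(n+2)L\big)-(K_X+\Delta)$$
is the sum of an ample divisor and a nef divisor.

(2) Let $\xi$ be the tautological divisor on $\mathbb P(\mathcal E)$, which has dimension $n+r-1$. For rational $t>n+r$, Theorem A shows that
$$K_{\mathbb P(\mathcal E)}+t\xi=(t-r)\xi+K_X+\det\mathcal E$$
is ample. This says that the $\mathbb Q$-twisted bundle $\mathcal E\langle(K_X+\det\mathcal E)/(t-r)\rangle$ is ample. Its determinant $(rK_X+t\det\mathcal E)/(t-r)$ is then ample [Laz, §6.2]. Taking $t=rs$ proves the assertion for rational $s$, and convexity gives it for real $s$.

For $\mathcal E=\bigwedge^kT_X$ we have $\det\mathcal E=-\binom{n-1}{k-1}K_X$, so $-K_X$ is ample. ∎
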